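\documentclass[journal,onecolumn]{IEEEtran}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\X}{\mathbf X}
\newcommand{\D}{\mathbf D}
\newcommand{\bt}{\mathbf t}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cM}{\mathcal M}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}
\newcommand{\sJ}{\mathsf J}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\syn}{syn}
\DeclareMathOperator{\tr}{tr}

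\begin{document}
\title{Common Information Beyond Two Sources:\\ Single Letter Endpoints and an Uncomputable Tradeoff}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For two sources, the common information (CI) of Wyner and that of G\'acs and K\"orner are the endpoints of the tradeoff between the transmit and receive rates of the Gray-Wyner network. For three or more sources, with a link to every subset of the receivers, the rate region has remained open. We first give a single letter characterization of the minimum sum rate face of the lossy region, for any number of receivers and any family of links. This yields a formula for the lossy Wyner CI of any number of sources. It also extends Ahlswede's theorem on two descriptions without excess rate to any number of descriptions. In the lossless case both endpoints of the tradeoff are computable. We then show that the tradeoff itself is not: for three finite memoryless sources, no algorithm approximates the minimum of a given weighted average of the transmit and receive rates to within one nat. Hence the three-receiver Gray-Wyner region has no finite letter characterization with computable cardinality bounds. More generally, a network with private links has a computable region if and only if any two of its links reach nested or disjoint sets of receivers.
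\end{abstract}

\section{Introduction}

The two classical measures of the common information (CI) of a pair of random variables, due to G\'acs and K\"orner \cite{GK} and to Wyner \cite{Wyner}, are both operating points of the Gray-Wyner network \cite{GW,AK}. In this network one encoder serves two receivers through a shared link and two private links. Viswanatha, Akyol and Rose \cite{VAR} extended both measures to lossy reconstruction. They also showed that the two are the ends of one curve, which trades the total rate transmitted against the total rate received. Much more is now known for two sources. The Gray-Wyner region has been evaluated for Gaussian and doubly symmetric binary sources \cite{YuGW}, exact CI has been characterized \cite{YuExact}, and Wyner's CI has been shown to be NP-hard to compute \cite{BV}.

The applications behind this tradeoff, such as storage with selective retrieval \cite{fusion} and caching \cite{caching}, involve many sources, and a stored description may serve any subset of them. The two-source theory extends to networks with a single shared link \cite{XLC}. When shared links overlap, the rate region is not known even for three receivers \cite{caching}. This paper determines how much of the two-source picture survives.

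Our first result concerns Wyner's end of the curve. Theorem~\ref{thm:wyner} characterizes all rate tuples of minimum sum rate, for every network and all distortions. It contains the main theorem of \cite{VAR}, in the settings considered here, and Ahlswede's theorem on two descriptions without excess rate \cite{Ahlswede}. To our knowledge it is new already for three receivers, and for three descriptions with a decoder for every subset. The achievability argument is standard \cite{EGC,VKG}. The difficulty is the converse, because the messages of a good code are independent only up to $o(n)$ nats. In place of Ahlswede's wringing technique we copy each message many times, in the manner of \cite{ZY}, and pass to an exchangeable limit. This idea is adapted from the inflation technique of causal inference \cite{WSF,NW}.

Our second result, Theorem~\ref{thm:unc}, is that the rest of the region cannot be computed once two links overlap without being nested. Earlier undecidability theorems concern, for example, exact solvability in network coding, where the network is part of the input \cite{Li}, or channels with memory \cite{EP}. Here the network is fixed and has one encoder, the source is memoryless, and even approximation is impossible. We build a source whose optimal codes must be close to coset codes in the style of K\"orner and Marton \cite{KM}, over a non-abelian group. Group codes are known to be constrained by the subgroup structure \cite{KP}, and severely so in the non-abelian case \cite{IPE}. We use such constraints to make the code spell out a winning strategy in a game, and then apply the undecidability theorem of Bowen, Chapman and Vidick \cite{BCV}.

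Section~\ref{sec:prior} gives definitions and the results we quote. Sections~\ref{sec:wyner} and~\ref{sec:gk} treat the two notions of CI, and Section~\ref{sec:trade} treats the tradeoff.

\section{Prior Results}\label{sec:prior}

\subsection{The Gray-Wyner Network with $K$ Receivers}

Logarithms are natural and $[n]=\{1,\dots,n\}$. An encoder observes $n$ independent copies of $\X=(X_1,\dots,X_K)$. A \emph{network} is a family $\cF$ of nonempty subsets of $[K]$, called \emph{links}. The encoder sends a message $W_S$, a function of $\X^n$, on each link $S$. Receiver $j$ sees the links in $\partial j=\{S\in\cF:j\in S\}$ and reconstructs $X_j^n$. Singleton links are \emph{private}, and the network with all $2^K-1$ links is \emph{complete}.

Unless stated otherwise, all source and reconstruction alphabets are finite, with distortion measures $d_j\ge0$. Theorem~\ref{thm:wyner} also covers the \emph{quadratic setting}: real sources of finite variance, squared error, and all $D_j>0$.

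A tuple $R=(R_S)$ belongs to $\mathcal R(\D)$ if for every $\epsilon>0$ some code has rates at most $R_S+\epsilon$ and expected per-letter distortions at most $D_j+\epsilon$. The set of such pairs $(R,\D)$ is closed and convex. The \emph{lossless} region is $\mathcal R(\mathbf 0)$ under Hamming distortion. For $\cA\subseteq\cF$ write $R(\cA)=\sum_{S\in\cA}R_S$ and $W_\cA=(W_S)_{S\in\cA}$. The transmit rate and the receive rate are
\[
R_t=R(\cF),\qquad R_r=\sum_j\lambda_jR(\partial j),
\]
where the weight $\lambda_j>0$ reflects how often source $j$ is requested. Always $R_t\ge R_\X(\D)$, the joint rate distortion function. The plane $R_t=R_\X(\D)$ is the \emph{Pangloss plane}.

We call the region of a network \emph{computable} if an algorithm finds the minimum of any nonnegative weighted sum of the rates and distortions to any requested accuracy. Its input is the source distribution, the distortion measures and the weights, all rational. For the lossless region the distortions are omitted.

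\subsection{The Two Notions of Common Information}

Let $K=2$. The lossy Wyner CI is the least shared rate on the Pangloss plane. By \cite[Theorem 1]{VAR} it equals
\begin{equation}\label{eq:var}
\inf I(\X;U)\quad\text{subject to}\quad \hat X_1\leftrightarrow U\leftrightarrow\hat X_2,\qquad \X\leftrightarrow\hat\X\leftrightarrow U,
\end{equation}
where $P_{\hat\X|\X}$ attains $R_\X(\D)$.

For any $K$ and $S\subseteq[K]$, join two points of the support of $\X$ if they agree in some coordinate $j\in S$. The \emph{common part} $J_S$ is the connected component containing $\X$. For $K=2$, the G\'acs-K\"orner CI is $H(J_{\{1,2\}})$. It is the largest shared rate in the lossless region subject to $R(\partial j)=H(X_j)$ for $j=1,2$ \cite{AK}.

\subsection{Tools}

An array indexed by $\mathbb N^{\mathcal I}$, with $\mathcal I$ finite, is \emph{separately exchangeable} if its law is unchanged when the values of each index are permuted separately.

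\begin{fact}[{Aldous-Hoover \cite[Ch.~7]{Kallenberg}}]\label{f:ah}
Such an array, with entries in a Borel space, has the same law as an array $f\big((U_\cB[\bt_\cB])_{\cB\subseteq\mathcal I}\big)$, $\bt\in\mathbb N^{\mathcal I}$. Here $f$ is measurable, $\bt_\cB$ is the restriction of $\bt$ to $\cB$, and all the $U_\cB[\cdot]$ are independent and uniform on $[0,1)$.
\end{fact}

\begin{fact}[{Hypercontractivity \cite{AG}}]\label{f:hc}
If the common part of a finite pair $(X,Y)$ is constant, there is $\kappa>0$ such that $P(X^n\in A,Y^n\in B)\le\max\{P(X^n\in A),P(Y^n\in B)\}^{1+\kappa}$ for all $n,A,B$.
\end{fact}

For a subset $\cH$ of a group, $\cH^{(r)}$ denotes the set of products of $r$ elements of $\cH$.

\begin{fact}[{Balog-Szemer\'edi-Gowers \cite[Sec.~5]{Tao}}]\label{f:bsg}
Let $\Lambda\ge2$, and let a subset $A$ of a finite group contain at least $|A|^3/\Lambda$ quadruples with $a_1a_2^{-1}=a_3a_4^{-1}$. Then there are a set $\cH=\cH^{-1}\ni1$ and an element $g$ with $|A\cap g\cH|\ge\Lambda^{-c}|A|$ and $|\cH^{(r)}|\le\Lambda^{cr}|A|$ for all $r\ge1$. The constant $c$ is absolute.
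\end{fact}

\begin{fact}[{Polynomial Freiman-Ruzsa \cite[Theorem 1.1]{GGMT}}]\label{f:pfr}
If $A\subseteq\F_7^N$ is nonempty and $|A+A|\le\Lambda|A|$, then $A$ is covered by $(2\Lambda)^c$ cosets of a subspace of size at most $|A|$. The constant $c$ is absolute.
\end{fact}

A \emph{game} has finitely many questions $x$, with disjoint nonempty finite sets $\cV_x$ of variables. It has a distribution $\mu$ on pairs of questions, and the pairs in its support are called \emph{edges}. Each edge $xy$ has a list of rejected assignments $\varepsilon:\cV_x\cup\cV_y\to\{\pm1\}$. We may assume that every question lies in an edge.

Let $\sJ$ be the permutation matrix on $\Omega=[n]\times\{\pm\}$ that flips the sign. A \emph{strategy} gives each variable $a$ a permutation matrix $M_a$ on $\Omega$, so that for each $x$ the matrices $\sJ$ and $(M_a)_{a\in\cV_x}$ commute and square to $1$. Its \emph{loss} is
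\[
\sum_{xy}\mu(x,y)\sum_{\varepsilon\text{ rejected}}\frac1n\tr\Big[\frac{1-\sJ}2\prod_{a\in\cV_x}\frac{1+\varepsilon_aM_a}2\prod_{a\in\cV_y}\frac{1+\varepsilon_aM_a}2\Big].
\]

\begin{fact}[{\cite[Theorem 1.1]{BCV}, strengthening \cite{MIP}}]\label{f:bcv}
An algorithm maps each Turing machine $\cM$ to a game with the following properties. If $\cM$ halts, there is a strategy of loss $0$ in which $(M_a)_{a\in\cV_x\cup\cV_y}$ commute for every edge $xy$. If $\cM$ does not halt, every strategy has loss at least $1/2$.
\end{fact}

\section{Wyner's Lossy Common Information in General Networks}\label{sec:wyner}

\subsection{Definition}

For the complete network we define
\[
C_W(\X;\D)=\min\Big\{\sum_S(|S|-1)R_S:\ R\in\mathcal R(\D),\ R_t=R_\X(\D)\Big\}.
\]
With unit weights, this is the least excess of $R_r$ over $R_t$ when $R_t$ is minimal. For $K=2$ it is the quantity of \cite{VAR}.

\begin{defn}
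Random variables $Q$ and $V=(V_S)_{S\in\cF}$, with values in Borel spaces and jointly distributed with $\X$, are \emph{admissible} if there is $\hat\X$ such that:
\begin{itemize}
\item[(a)] $Q$ and the $V_S$ are mutually independent, and $Q$ is independent of $\X$;
\item[(b)] each $\hat X_j$ is a function $g_j(Q,V_{\partial j})$;
\item[(c)] $P_{\hat\X|\X}$ attains $R_\X(\D)$, and $\X\leftrightarrow\hat\X\leftrightarrow(Q,V)$.
\end{itemize}
\end{defn}

\subsection{Single Letter Characterization}

\begin{thm}\label{thm:wyner}
Consider any network, with finite alphabets or in the quadratic setting. A tuple $R$ on the Pangloss plane lies in $\mathcal R(\D)$ if and only if some admissible $(Q,V)$ satisfies
\begin{equation}\label{eq:main}
R(\cA)\ge I(\X;V_\cA|Q)\qquad\text{for all }\cA\subseteq\cF.
\end{equation}
\end{thm}

\begin{rem}
Multiple description coding is the case in which all $X_j$ are equal and there is one receiver for each set of descriptions. Thus Theorem~\ref{thm:wyner} solves the no excess rate problem for any number of descriptions.
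\end{rem}

\begin{rem}
In the lossless case, a network can reach $R_t=H(\X)$ if and only if its receivers can generate a single copy of $\X$ exactly from independent random variables placed on the links.
\end{rem}

The \emph{total correlation} of a family of finite random variables is the sum of their entropies minus their joint entropy. It bounds the mutual information between any two disjoint subfamilies.

\begin{lem}\label{lem:copy}
Let $W=(W_S)_{S\in\cF}$ have total correlation $\Theta$. For every $m$ there are random variables $W_S^t$, $S\in\cF$, $t\in[m]$, such that:
\begin{itemize}
\item every selection $(W_S^{t_S})_{S\in\cF}$ has the law of $W$;
\item the joint law is invariant under permuting the superscripts separately for each $S$;
\item the total correlation of all the $W_S^t$ is at most $m^{|\cF|}\Theta$.
\end{itemize}
\end{lem}

\begin{proof}
Treat the links one at a time. At link $S$, let $Y$ consist of all other variables currently present, and replace $W_S$ by $m$ conditionally independent copies given $Y$. Each $(W_S^t,Y)$ has the law of $(W_S,Y)$. The new law is symmetric in the new copies and retains the earlier symmetries. If $Y$ has total correlation $\Theta_Y$, the overall total correlation changes from $\Theta_Y+I(W_S;Y)$ to $\Theta_Y+mI(W_S;Y)$. It therefore grows by a factor of at most $m$.
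\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wyner}]
\emph{Achievability.} We use only (a), (b) and the distortion constraints. Suppose first that all variables are finite, and order the links as $S_1,S_2,\dots$. Fix a typical sequence $q^n$ and draw an independent codebook for each link from $P_{V_S}$. For each link in turn, the encoder picks a codeword jointly typical with $q^n$, the source block and the earlier codewords. By the covering lemma \cite{EK}, this succeeds at rates above
\begin{equation}\label{eq:vertex}
I(V_{S_l};Q,\X,V_{S_1},\dots,V_{S_{l-1}})=I(\X;V_{S_l}|Q,V_{S_1},\dots,V_{S_{l-1}}).
\end{equation}
Receiver $j$ applies $g_j$ letter by letter. The left side of \eqref{eq:vertex} shows that $\cA\mapsto I(\X;V_\cA|Q)$ is increasing and supermodular. So the tuples \eqref{eq:vertex}, over all orders, are the vertices of the polyhedron \eqref{eq:main}, and time sharing achieves all of it.

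In general, quantize $Q$ and each $V_S$ separately, and in the quadratic setting quantize $\X$ as well. This preserves (a) and does not increase $I(\X;Q,V_\cA)$. As the quantizers are refined, $g_j$ is approximated by functions of the quantized variables, in probability or in $L^2$ respectively. Closedness of the region completes the argument.

\emph{Converse.} Take a code with rates at most $R_S+\epsilon$ and distortions at most $D_j+\epsilon$. Since $H(W)\ge nR_\X(\D+\epsilon\mathbf 1)$, the total correlation of its messages satisfies
\[
\Theta/n\le R_\X(\D)+|\cF|\epsilon-R_\X(\D+\epsilon\mathbf 1).
\]
This tends to $0$ with $\epsilon$, by compactness for finite alphabets and by convexity in the quadratic setting. Given $m$, choose $\epsilon$ so that $|\cF|\epsilon+m^{|\cF|}\Theta/n\le1/m$, and apply Lemma~\ref{lem:copy}.

Let $\mathcal I=\cF\cup\{*\}$. For $\bt\in[m]^{\mathcal I}$ put $W[\bt]=(W_S^{t_S})_{S\in\cF}$. Given all the copies, draw a source block from $P(\X^n\,|\,W=W[\bt])$, independently for each $\bt$. Also apply the decoders to $W[\bt]$. Let $(\X[\bt],\hat\X[\bt])$ be the source and reconstruction letters at a uniformly random time, the same for all $\bt$. This array is invariant under separate permutations of the indices. Each entry has the correct source law and distortions at most $D_j+\epsilon$. Moreover, $\hat X_j[\bt]$ depends on $\bt$ only through $\bt_{\partial j}$.

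Fix $\cA\subseteq\cF$. Let $\bt^k$ equal $1$ on $\cA$ and $k$ on $\mathcal I\setminus\cA$. These indices are distinct because of the coordinate $*$. Let $\X^n$ be the block drawn at $\bt^1$, and let $W'$ consist of all copies with superscript above $1$. The blocks at $\bt^2,\bt^3,\dots$ are generated from $(W^1_\cA,W')$, and the letters of $\X^n$ are independent. Hence, for $r\le m$,
\begin{align}
nI\big(\X[\bt^1];\X[\bt^2],\dots,\X[\bt^r]\big)&\le\sum_{i=1}^nI(\X_i;W_\cA^1,W')\le I(\X^n;W_\cA^1,W')\nonumber\\
&\le H(W_\cA)+I(W[\bt^1];W')\le n\big(R(\cA)+1/m\big).\label{eq:finite}
\end{align}

Let $m\to\infty$. The entries are tight, so along a subsequence all finite dimensional laws converge weakly. The limit is a separately exchangeable array on $\mathbb N^{\mathcal I}$, for which we keep the same notation. By lower semicontinuity, its distortions are at most $D_j$, and the mutual information on the left of \eqref{eq:finite} is at most $R(\cA)$ for every $r$. The equalities among the $\hat X_j[\bt]$ persist.

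Represent the limit by Fact~\ref{f:ah}. Write $\X$, $\hat\X$ and $U_\cB$ for the variables at index $(1,\dots,1)$, and let $G_\cA=(U_\cB)_{\cB\subseteq\cA}$. Given $G_\cA$, the entries at $\bt^1,\bt^2,\dots$ are independent and identically distributed. This has two consequences.

First, for $\cA=\partial j$ the variables $\hat X_j[\bt^k]$ are also equal. So $\hat X_j$ is a function of $G_{\partial j}$. Second, by the law of large numbers, the conditional law $\pi$ of $\X$ given $G_\cA$ is a function of $(\X[\bt^k])_{k\ge2}$. So
\[
I(\X;G_\cA)=I(\X;\pi)\le R(\cA).
\]
Taking $\cA=\emptyset$ shows that $Q=U_\emptyset$ is independent of $\X$.

It remains to place the variables $U_\cB$ on single links. For nonempty $\cB\subseteq\cF$, use fresh randomness to write $U_\cB=\sum_{S\in\cB}U_{\cB,S}\bmod1$ with independent uniform shares. Let $V_S=(U_{\cB,S})_{\cB\ni S}$. Then (a) holds. A proper subset of the shares of $U_\cB$ reveals nothing about it. Hence $(Q,V_\cA)$ is equivalent to $G_\cA$ together with noise independent of $(\X,G_\cA)$, which gives (b) and \eqref{eq:main}. Finally,
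\[
R_\X(\D)\le I(\X;\hat\X)\le I(\X;Q,V)\le R_t=R_\X(\D),
\]
which gives (c).
\end{proof}

\begin{cor}\label{cor:cw}
In the complete network, with $\lambda(S)=\sum_{j\in S}\lambda_j$, the least receive rate on the Pangloss plane is
\begin{equation}\label{eq:weighted}
\min\int_0^\infty I\big(\X;(V_S)_{\lambda(S)>\theta}\,\big|\,Q\big)\,d\theta,
\end{equation}
where the minimum is over admissible $(Q,V)$. In particular,
\[
C_W(\X;\D)=\min\sum_{k=2}^KI\big(\X;(V_S)_{|S|\ge k}\,\big|\,Q\big).
\]
In the lossless case these quantities are computable.
\end{cor}

\begin{proof}
We have $R_r=\int_0^\infty R(\{S:\lambda(S)>\theta\})\,d\theta$, so \eqref{eq:main} gives the lower bound. The vertex \eqref{eq:vertex}, with the links in decreasing order of $\lambda(S)$, meets it. The minimum exists because the Pangloss face is compact and nonempty. Computability is proved in Appendix A.
\end{proof}

For $K=2$, setting $U=(Q,V_{\{1,2\}})$ recovers \eqref{eq:var}.

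\section{The G\'acs-K\"orner Common Information in General Networks}\label{sec:gk}

\subsection{Definition}

At the other end of the lossless tradeoff, each receiver gets no more than it needs: $R(\partial j)=H(X_j)$ for all $j$. We define $C_{GK}(\X)$ as the largest value of $\sum_jH(X_j)-R_t$ under this constraint.

\subsection{Single Letter Characterization}

This endpoint yields to standard methods, and $C_{GK}(\X)$ is the value of a linear program.

\begin{thm}\label{thm:gk}
Let $\cF$ contain all private links. A tuple $R\ge0$ with $R(\partial j)=H(X_j)$ for all $j$ lies in the lossless region if and only if $R(\cA)\le H(J_\cA)$ for all $j$ and all $\cA\subseteq\partial j$, where $J_\cA=(J_S)_{S\in\cA}$.
\end{thm}

\begin{proof}
\emph{Achievability.} Send a random bin index of $J_S^n$ on link $S$. Since $H(J_{\partial j})=H(X_j)$, the conditions say that $R(\cA)\ge H(J_\cA|J_{\partial j\setminus\cA})$. These are the Slepian-Wolf conditions at receiver $j$ \cite{EK}.

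\emph{Converse.} Fano's inequality gives $I(X_j^n;W_{\partial j})\ge nR(\partial j)-o(n)$. Hence $H(W_{\partial j}|X_j^n)=o(n)$, and $H(W_\cA)\ge nR(\cA)-o(n)$ for $\cA\subseteq\partial j$. It therefore suffices to show that $H(W_S|J_S^n)=o(n)$.

Let $i$ be a uniformly random time, and let $U$ consist of $i$, $W_S$, $\X^{i-1}$ and the values of $J_S$ at all other times. For the letter at time $i$, the chain rule gives
\[
nI(\X;U|J_S)=H(W_S|J_S^n),\qquad nI(\X;U|X_j)\le H(W_S|X_j^n)=o(n)\quad(j\in S).
\]
Each of these mutual informations is the mean of a conditional divergence between the posterior $q=P_{\X|U}$ and $P_\X$, a continuous function of $q$. If the divergences given $X_j$ vanish for all $j\in S$, then $q/P_\X$ is a function of each such $X_j$. It is then a function of $J_S$, and the divergence given $J_S$ vanishes too. By compactness of the simplex, $I(\X;U|J_S)\to0$.
\end{proof}

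\section{Uncomputability of the Transmit-Receive Rate Tradeoff}\label{sec:trade}

\subsection{Motivation and Statement}

With both endpoints known, one might expect a formula for the curve between them, as for two sources \cite{VAR}. Call a network \emph{laminar} if any two of its links are nested or disjoint.

\begin{thm}\label{thm:unc}
(i) Consider the lossless region of the complete network with three receivers. No algorithm, given a rational source distribution and positive rational weights $\lambda_0,\dots,\lambda_3$ of sum one, finds
\[
\min\Big\{\lambda_0R_t+\sum_{j=1}^3\lambda_jR(\partial j)\Big\}
\]
to within one nat.

(ii) Fix a network that contains all private links. If it is laminar, its lossless and lossy regions are computable. Otherwise neither is.
\end{thm}

\begin{rem}
The proof shows that no algorithm can certify every non-achievable rate tuple. This excludes any finite letter formula whose auxiliary variables have computable cardinality bounds, since a search over a fine grid of distributions would then provide such certificates.
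\end{rem}

The negative statements follow from the next proposition.

\begin{prop}\label{prop}
From a Turing machine $\cM$ one can compute a finite group $\Gamma$ and a generating set $\cT\ni1$ with $|\cT|^2=|\Gamma|$, such that the following holds. Let $X_1$ and $X_3$ be independent and uniform on $\Gamma$ and $\cT$ respectively. Let $X_2=X_1X_3$ and $h=\log|\cT|$. Let $R^*$ give rate $h$ to the links $\{1\},\{2\},\{1,3\},\{2,3\}$ and rate $0$ to all others. Then $R^*$ lies in the lossless region if and only if $\cM$ halts.
\end{prop}

Fix $\cM$ and its game from Fact~\ref{f:bcv}. All constants below may depend on $\cM$.

\subsection{From Games to Syndromes}

The \emph{generators} are a dummy symbol $0$ and three symbols $a,a',a''$ for each variable $a$. The \emph{tests} are the following expressions in $\sJ$ and permutation matrices on $\Omega$:
\begin{align}
&M_aM_{a'}-1,\quad M_{a'}M_{a''}-1,\quad M_{a''}M_a-1,\quad \sJ M_a\sJ M_{a'}-1&&\text{for each variable }a,\label{eq:t1}\\
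&M_aM_bM_{a'}M_{b'}-1&&\text{for distinct }a,b\in\cV_x\cup\cV_y,\label{eq:t2}\\
&(1-\sJ)\textstyle\prod_{a\in\cV_x\cup\cV_y}(1+\varepsilon_aM_a)&&\text{for each rejected }\varepsilon.\label{eq:t3}
\end{align}
Here $xy$ ranges over the edges, and in \eqref{eq:t3} the factors from $\cV_x$ come first. Every test has the form
\begin{equation}\label{eq:form}
P=c+(\alpha_q+\beta_qM_{a_q})\cdots(\alpha_1+\beta_1M_{a_1}),
\end{equation}
with $q\ge1$, distinct generators $a_i\ne0$, and $c,\alpha_i,\beta_i\in\Z+\Z\sJ$.

\begin{lem}\label{lem:tests}
If $\cM$ halts, all tests vanish for some permutation matrices with $M_0=1$. Conversely, suppose that along a sequence $n\to\infty$ there are permutation matrices for which every test has only $o(n)$ diagonal entries that are nonzero modulo $3$. Then $\cM$ halts.
\end{lem}

\begin{proof}
For the first claim, take the strategy of Fact~\ref{f:bcv} and put $M_{a'}=M_{a''}=M_a$. Test \eqref{eq:t3} is then a multiple of a projection of trace zero, so it vanishes.

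For the converse, note that if $M$ is a permutation matrix, then $M-1$ has diagonal entry $-1$ at every point moved by $M$. So \eqref{eq:t1} and \eqref{eq:t2} show that, outside $o(n)$ points, $M_a=M_{a'}=M_{a''}$, $M_a^2=1$, and the required commutation relations hold.

For $\cV=\cV_x$ or $\cV=\cV_x\cup\cV_y$, let $\Omega_\cV$ be the union of the orbits of $\langle\sJ,M_a:a\in\cV\rangle$ on which these matrices commute and square to $1$. Suppose the relations hold at all points within $|\cV|+3$ steps of $\omega$. Then the points $\sJ^e\prod_aM_a^{e_a}\omega$, with exponents in $\{0,1\}$, form such an orbit. Hence $|\Omega\setminus\Omega_\cV|=o(n)$.

At $\omega\in\Omega_{\cV_x\cup\cV_y}$, the diagonal entry of \eqref{eq:t3} is the sum of a character of an elementary abelian $2$-group over the stabilizer of $\omega$. It is $0$ or a power of $2$, so it is $0$ whenever it is $0$ modulo $3$. Thus \eqref{eq:t3} has trace $o(n)$. Now redefine $M_a$, for $a\in\cV_x$, to be the identity off $\Omega_{\cV_x}$. This gives a strategy and changes the traces by $o(n)$. Its loss tends to $0$, so $\cM$ halts.
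\end{proof}

Let $d$ be twice the number of generators. A vector $t\in\F_3^d$ has one block $t_a\in\F_3^{\{\pm\}}$ for each generator, and $\sJ$ swaps the two entries of a block. A \emph{tile} is a set of $3^d$ points $z=(z_\sL,z_\sR)\in\F_3^d\times\F_3^d$ that contains $0$. We use the following tiles.
\begin{itemize}
\item The \emph{right tile} is $\{z_\sL=0\}$.
\item The \emph{spanning tile} has parameters $\xi_1,\dots,\xi_d$, listed block by block with the dummy block first. The $i$th entries of $(z_\sL,z_\sR)$ are $(\xi_i^2,\xi_i+\xi_i^2)$ for $i\le2$, and $(\xi_1\xi_2\xi_{i-2},\xi_i)$ for $i\ge3$. These $2d$ functions are linearly independent, so the tile spans $\F_3^{2d}$.
\item The \emph{tile of a generator} $a$ is $\{z_{\sR,a}=0,\ z_{\sL,b}=0\text{ for all }b\ne a\}$.
\item The \emph{tile of a test} \eqref{eq:form} has parameter $t\in\F_3^d$. Put $w_0=t_0^2$, squared entrywise, and $w_i=\alpha_iw_{i-1}+\beta_it_{a_i}$. Set
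\[
z_{\sL,a_i}=w_{i-1},\qquad z_{\sR,0}=t_0-w_q-cw_0,\qquad z_{\sR,a}=t_a\quad(a\neq0),
\]
with all other left blocks zero. The point $z$ determines $w_0$, then every $w_i$, and then $t$. So the tile has $3^d$ points.
\end{itemize}
List these as $T_0,\dots,T_{k-1}$, where $T_0$ is the spanning tile and both $T_1$ and $T_{k-1}$ are the right tile.

For $n$ letters put $m=dn$. A point of $T_j^n$ lies in $\F_3^m\times\F_3^m$, and its blocks lie in $\F_3^\Omega$. For an $m\times m$ permutation matrix $\sigma$, the \emph{syndrome} is $\syn_\sigma(z)=z_\sR-\sigma z_\sL$.

\begin{lem}\label{lem:tiles}
If $\cM$ halts, there are $n$ and $\sigma$ such that $\syn_\sigma$ is injective on every $T_j^n$. Conversely, if along a sequence $n\to\infty$ there are $\sigma$ with $|\syn_\sigma(T_j^n)|\ge3^{m-o(n)}$ for all $j$, then $\cM$ halts.
\end{lem}

\begin{proof}
Suppose $\sigma=\bigoplus_aM_a$ is block diagonal. In the tile of a test $P$, let $\Delta$ denote the difference of a quantity between two parameter values. Their syndromes agree if and only if $\Delta t_a=0$ for $a\notin\{0,a_1,\dots,a_q\}$ and
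\begin{equation}\label{eq:coll}
\Delta t_{a_i}=M_{a_i}\Delta w_{i-1}\quad(1\le i\le q),\qquad \Delta t_0=P\,\Delta(t_0^2).
\end{equation}
Indeed, the first set of equations gives $\Delta w_i=(\alpha_i+\beta_iM_{a_i})\Delta w_{i-1}$.

If $\cM$ halts, take the matrices of Lemma~\ref{lem:tests}. Since $P=0$, \eqref{eq:coll} gives $\Delta t_0=0$ and then $\Delta t=0$. In the spanning tile, the syndrome reveals the dummy block because $M_0=1$, and then reveals the other blocks in order. Injectivity on the remaining tiles is clear.

Conversely, the syndromes of the tile of generator $a$ form a subspace. Its codimension is the number of coordinates that $\sigma$ moves out of block $a$, so this number is $o(n)$. Changing $\sigma$ at $o(n)$ coordinates therefore makes it block diagonal. This changes the numbers of syndromes by factors $3^{o(n)}$.

Fix a test $P$ and a point $\omega$ with $P_{\omega\omega}\ne0$ in $\F_3$. Let $e_\omega$ be its unit vector and $v=Pe_\omega$. Since $v_\omega\neq0$, the equation $(t_0+v)^2-t_0^2=e_\omega$ can be solved entry by entry, with $t_0$ vanishing wherever $v$ does. Let the other blocks of $t$ be zero. Define $t'=t+\Delta t$ by $\Delta t_0=v$ and \eqref{eq:coll}. This gives two distinct points $z,z'$ with the same syndrome.

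Both vanish outside a set $B_\omega\subseteq[n]$ of letters, namely the ball of radius $q$ about the letter of $\omega$ in the bounded degree graph on $[n]$ defined by the $M_a$. If there are $b$ such points $\omega$, we can choose $b/C$ disjoint balls of size at most $C$, for a constant $C$. Replacing the pattern $z'$ by $z$ on a ball never changes a syndrome. So every syndrome comes from a point that avoids all the chosen patterns $z'$, and the number of syndromes is at most $3^m(1-3^{-dC})^{b/C}$. Hence $b=o(n)$, and Lemma~\ref{lem:tests} applies.
\end{proof}

\subsection{The Source and the Achievability Proof}

Since $18^3\equiv1\pmod{49}$, the rule
\[
(u,s)(u',s')=(u+18^su',\,s+s')
\]
makes $G=\Z_{49}\times\Z_{3^k}$ a group. Let $\Gamma=G^d\times G^d$. We write its elements as pairs of vectors $(u,s)$, each with a left and a right half. Reading $\F_3$ as $\{0,1,2\}$, let $\cT$ consist of the $(u,s)$ with
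\[
s=\sum_{j<k}3^jz_j\quad(z_j\in T_j),\qquad u_\sR\in\{0,\dots,6\}^d,\qquad u_\sL\equiv z_{1,\sR}\pmod7.
\]
Then $1\in\cT$ and $|\cT|=|G|^d$.

To see that $\cT$ generates $\Gamma$, note that it contains $(e_{\sR,i},0)$ and $(e_{\sL,i},3e_{\sR,i})$ for every $i$. The $3^{k-1}$th power of the latter is $(3^{k-1}e_{\sL,i},0)$, so we obtain every $(u,0)$. The $s$-parts generate $\Z_{3^k}^{2d}$ because $T_0$ spans. It follows that the common part of $(X_1,X_2)$ is constant.

\begin{proof}[Proof of Proposition~\ref{prop}, achievability]
Let $\cM$ halt, and take $n,\sigma$ from Lemma~\ref{lem:tiles}. Write $x$, $y=xz$ and $z$ for the three source blocks. Send
\[
W_1=x_\sL,\qquad W_{13}=(\sigma x_\sL)^{-1}x_\sR,\qquad W_2=y_\sL,\qquad W_{23}=(\sigma y_\sL)^{-1}y_\sR.
\]
Each message lies in $G^m$ and so has rate $h$. Receivers 1 and 2 clearly recover $x$ and $y$.

Receiver 3 knows that $z=(u,s)$ satisfies $(\sigma z_\sL)W_{23}=W_{13}z_\sR$. The $s$-component of this equation gives $s_\sR-\sigma s_\sL$. Lemma~\ref{lem:tiles} then recovers the digits $z_0,z_1,\dots$ in turn. The $u$-component now gives $18^{s'}u_\sR-\sigma u_\sL$, where $s'$ is the $s$-part of $W_{13}$. Since $u_\sL$ is known modulo $7$, this determines $u_\sR$ and then $u_\sL$.
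\end{proof}

\subsection{The Converse}

\begin{proof}[Proof of Proposition~\ref{prop}, converse]
Suppose $R^*$ is achievable. Take a sequence of codes approaching it, with $n\to\infty$. Write $A\lesssim B$ for $A\le e^{o(n)}B$, and let $N=|\cT|^n$, so that $|\Gamma^n|=N^2$.

\emph{Step 1: an approximate subgroup.} For at least half of the source blocks, the receivers make only $o(n)$ symbol errors. There are $e^{o(n)}$ possible lists of corrections and $e^{o(n)}$ values of the zero-rate messages. Fix the most frequent combination. We obtain a set $\mathcal E$ of $\gtrsim N^3$ pairs $(x,z)$ on which $(W_{13},W_1)$ determines $x$, $(W_{23},W_2)$ determines $y=xz$, and $(W_{13},W_{23})$ determines $z$.

Let $A_\alpha$ be the set of $x$ occurring in $\mathcal E$ with $W_{13}=\alpha$. Let $B_\beta$ be the set of $y$ occurring with $W_{23}=\beta$. There are $\lesssim N$ such sets, each of size $\lesssim N$. They may overlap, because the encoder sees both $x$ and $y$.

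Delete from $\mathcal E$ the pairs whose $y$ lies in more than $\Lambda$ of the sets $B_\beta$. Then delete the pairs whose value of $(W_{13},x)$ occurs in fewer than $N/\Lambda$ remaining pairs. Each deletion removes $\lesssim N^3/\Lambda$ pairs, so for a suitable $\Lambda=e^{o(n)}$ at least half remain. Redefine $\mathcal E$, $A_\alpha$ and $B_\beta$ accordingly. Since $(\alpha,\beta,y)$ determines $(x,z)$, we have
\begin{equation}\label{eq:hered}
|A'\cT^n|\ge|A'|N/\Lambda^2\qquad\text{for every }A'\subseteq A_\alpha.
\end{equation}

By the Cauchy-Schwarz inequality, there are $\gtrsim N^4$ triples $(x,x',z)$ such that $(x,z)$ and $(x',z)$ lie in $\mathcal E$ and have the same $(W_{13},W_{23})$. For such a triple let $g=x'x^{-1}=(x'z)(xz)^{-1}$. Let $F_g$ be the set of $x$ such that $x$ and $gx$ lie in a common $A_\alpha$. Define $F_g'$ in the same way from the $B_\beta$, and put $\nu_g=\max(|F_g|,|F'_g|)/N^2$. Then
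\[
\sum_g\nu_g\le N^{-2}\Big(\sum_\alpha|A_\alpha|^2+\sum_\beta|B_\beta|^2\Big)\lesssim N.
\]
A triple with quotient $g$ has $x\in F_g$ and $xz\in F_g'$. By Fact~\ref{f:hc}, there are at most $N^3\nu_g^{1+\kappa}$ such triples. Hence, for some $\theta=e^{-o(n)}$, at least half of all the triples have $\nu_g\ge\theta$. Only $\lesssim N$ elements $g$ have this property.

Fix the most frequent $z$ and $\alpha$ among these triples. Then $A_\alpha$ contains $\gtrsim N^2$ pairs whose quotients take $\lesssim N$ values. It therefore contains $\gtrsim N^3$ quadruples as in Fact~\ref{f:bsg}. That fact and \eqref{eq:hered} give a set $\cH=\cH^{-1}\ni1$ with
\begin{equation}\label{eq:approx}
|\cH^{(r)}|\lesssim N\quad\text{for each fixed }r,\qquad|\cH\cT^n|\gtrsim N^2.
\end{equation}

\emph{Step 2: one code serves all the tiles.} Define
\[
\cS_3(r)=\{x\in\F_3^{2m}:(0,3^{k-1}x)\in\cH^{(r)}\},\qquad \cS_7(r)=\{v\in\F_7^{2m}:(7v,0)\in\cH^{(r)}\}.
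\]
Let $\Sigma$ be a subgroup with $\Sigma\cT^n=\cT^n$. The set $\cH$ meets at most $|\cH^{(r+1)}|/|\cH^{(r)}\cap\Sigma|$ cosets $g\Sigma$, and each contributes at most $N$ points to $\cH\cT^n$. So \eqref{eq:approx} gives $|\cH^{(r)}\cap\Sigma|\lesssim1$.

This applies to $\Sigma=\{(0,3^{k-1}x):x_\sL=0\}$ and to $\Sigma=\{(7v,0):v_\sR=0\}$. Hence the left projection of $\cS_3(r)$ and the right projection of $\cS_7(r)$ have fibers of size $\lesssim1$. In particular,
\begin{equation}\label{eq:small}
|\cS_p(r)|\lesssim p^m\qquad(p=3,7,\ r\text{ fixed}).
\end{equation}

Consider the normal subgroups $\Gamma_j=\{(u,s):s\equiv0\bmod3^j\}$ of $\Gamma^n$ for $0\le j\le k$, followed by $\Gamma_{k+1}=\{(7u,0)\}$ and $\Gamma_{k+2}=\{1\}$. The lowest unconstrained digit identifies $\Gamma_j/\Gamma_{j+1}$ with $\F_{p_j}^{2m}$, where $p_j=3$ for $j<k$ and $p_j=7$ otherwise. Let $C_j$ be the image of $\cH^{(2)}\cap\Gamma_j$ in this quotient.

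If $j<k$ and $g\in\Gamma_j$ has image $x$, then $g^{49\cdot3^{k-1-j}}=(0,3^{k-1}x)$. Also $(u,0)^7=(7u,0)$. Writing $r_0=98\cdot3^{k-1}$ and $\cS_p=\cS_p(r_0)$, we conclude that $C_j\subseteq\cS_{p_j}$ for every $j$.

Put $T_k=\{v\in\F_7^{2d}:v_\sL=0\}$ and $T_{k+1}=\{v\in\F_7^{2d}:v_\sR=0\}$. For every $j$ and $t\in\cT^n$, the image of $\cT^nt^{-1}\cap\Gamma_j$ is a translate of $T_j^n$. The set $\cT^n$ meets $\prod_{i<j}p_i^m$ cosets of $\Gamma_j$. The set $\cH$ meets at most $\prod_{i<j}|C_i|\lesssim\prod_{i<j}p_i^m$ cosets. So $\cH\cT^n$ is covered by $\lesssim[\Gamma_0:\Gamma_j]$ sets of the form
\[
g\,(\cH^{(2)}\cap\Gamma_j)(\cT^nt^{-1}\cap\Gamma_j)\,t,
\]
each of size at most $|C_j+T_j^n|\,|\Gamma_{j+1}|$. By \eqref{eq:approx},
\begin{equation}\label{eq:cover}
|\cS_{p_j}+T_j^n|\ge|C_j+T_j^n|\gtrsim p_j^{2m}\qquad(0\le j\le k+1).
\end{equation}
In particular $|C_0|\gtrsim3^m$. Since $C_0\subseteq\cS_3$, its left projection also has size $\gtrsim3^m$.

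\emph{Step 3: a subspace that splits in many ways.} By \eqref{eq:cover} for $j=k,k+1$, both projections of $\cS_7$ have size $\gtrsim7^m$. By \eqref{eq:small}, $|\cS_7+\cS_7|\lesssim7^m$. Fact~\ref{f:pfr} therefore covers $\cS_7$ by $e^{o(n)}$ cosets of a subspace $V$. This subspace and both its projections have dimension $m+o(n)$. Some coset contains a set $\cS'\subseteq\cS_7$ of size $\gtrsim7^m$.

For $x\in\F_3^{2m}$ let $\Delta_x$ be the diagonal matrix over $\F_7$ with entries $4^{x_i}$. Put
\[
\delta(x)=\dim V-\dim(V\cap\Delta_xV).
\]
This function is subadditive and is at most the Hamming weight of $x$. Conjugation by an element of $\cH^{(2)}$ with image $x\in C_0$ sends $(7v,0)$ to $(7\Delta_xv,0)$. Hence
\[
\frac{|\cS'|^2}{|V\cap\Delta_xV|}\le|\cS'+\Delta_x\cS'|\le|\cS_7(2r_0+4)|\lesssim7^m.
\]
So $\delta(x)=o(n)$, uniformly for $x\in C_0$.

By the blowing-up lemma \cite{CK}, a Hamming neighborhood of radius $o(n)$ of the left projection of $C_0$ contains more than half of $\F_3^m$. Every vector is a sum of two elements of this neighborhood. So for every set $E$ of left coordinates there is $x$ with $x_\sL=1_E$ and $\delta(x)=o(n)$.

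The subspace $V\cap\Delta_xV\cap\Delta_x^2V$ has codimension $o(n)$ in $V$. It is invariant under $\Delta_x$, since $\Delta_x^3=1$, so it splits along the eigenspaces of $\Delta_x$. Let $\rk(Z)$ be the dimension of the projection of $V$ onto a set $Z$ of coordinates. If $E'$ is the set of right coordinates with $x_i=1$, the splitting gives
\begin{equation}\label{eq:split}
\rk(E\cup E')+\rk\big((E\cup E')^c\big)\le m+o(m).
\end{equation}
The following lemma is proved in Appendix C.

\begin{lem}\label{lem:rigid}
Let $V$ be a linear code with $m$ left and $m$ right coordinates, each half having rank $m-o(m)$. Suppose that for every set $E$ of left coordinates some set $E'$ of right coordinates satisfies \eqref{eq:split}, uniformly in $E$. Then there are a bijection $\sigma$ from left to right coordinates and a subspace $V_0\subseteq V$ of codimension $o(m)$ with the following property. For all but $o(m)$ left coordinates $i$, there is $c_i\ne0$ such that $v_{\sigma(i)}=c_iv_i$ for all $v\in V_0$.
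\end{lem}

\emph{Step 4: syndromes.} Let $x\in C_0$. The space $V_0\cap\Delta_xV_0$ has dimension $m+o(n)$, and so does its left projection. Its vectors vanish at each non-exceptional $i$ with $x_i\ne x_{\sigma(i)}$. Hence $\syn_\sigma(x)$ has weight $o(n)$.

Thus $\syn_\sigma$ takes $e^{o(n)}$ values on $C_0$, and is constant on a subset $C'$ of size $\gtrsim3^m$. By \eqref{eq:small},
\[
|C'|\,|\syn_\sigma(\cS_3)|\le|C'+\cS_3|\lesssim3^m,
\]
so $|\syn_\sigma(\cS_3)|\lesssim1$. For $j<k$, \eqref{eq:cover} now gives
\[
3^{2m}\lesssim|\cS_3+T_j^n|\le3^m\,|\syn_\sigma(\cS_3)|\,|\syn_\sigma(T_j^n)|\lesssim3^m|\syn_\sigma(T_j^n)|.
\]
By Lemma~\ref{lem:tiles}, $\cM$ halts.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:unc}}

\begin{proof}
A point outside a closed, convex, upward closed subset of the nonnegative orthant is strictly separated from it by positive rational weights. If the weighted minima over such a set were computable, a search through the weights would detect every computable point outside it. Non-halting cannot be detected in this way. So it suffices to find a computable point that belongs to the relevant set if and only if $\cM$ halts.

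(i) For the source of Proposition~\ref{prop}, consider the constraints $R_t\le4h$ and $R(\partial j)\le2h$ for $j=1,2,3$. The tuple $R^*$ satisfies them. Conversely, let an achievable $R$ satisfy them. Then $R(\partial1)=R(\partial2)=2h=H(X_1)=H(X_2)$. Since $(X_1,X_2)$ has G\'acs-K\"orner CI zero, $R_{12}=R_{123}=0$. It follows that $R_t=4h+R_3$, so $R_3=0$.

Receivers 1 and 3 together recover a source of entropy $3h$, so $R_{23}\ge h$. Likewise $R_{13}\ge h$. The bound on $R(\partial3)$ then forces $R=R^*$. Hence the minimum in (i) cannot be computed to arbitrary accuracy. Replacing the source by its $r$-fold product multiplies the minimum by $r$, so accuracy one is also impossible.

(ii) Laminar networks are treated in Appendix B. Otherwise there are links $S,S'$ and receivers, which we number so that $1\in S\setminus S'$, $2\in S'\setminus S$ and $3\in S\cap S'$. Give these receivers the sources of Proposition~\ref{prop}, and give all others constant sources. Put rate $h$ on $\{1\},\{2\},S,S'$ and rate $0$ elsewhere. This tuple is achievable at zero Hamming distortion if and only if $\cM$ halts.
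\end{proof}

\begin{rem}
In the complete network, repeating a receiver $\lambda_j$ times is equivalent to giving it the integer weight $\lambda_j$, because all copies can use the links of the cheapest one. So the unit weight tradeoff of \cite{VAR} is also uncomputable when $K$ is part of the input. We do not settle the case of unit weights with exactly three receivers.
\end{rem}

\section{Conclusion}

Wyner's lossy CI, and the whole Pangloss face on which it lies, has a single letter characterization in every Gray-Wyner network. So does the lossless G\'acs-K\"orner endpoint. The region between the two is computable for laminar networks and for no other network with private links. Three receivers and two overlapping shared links already suffice for this failure. The lossy G\'acs-K\"orner endpoint for more than two sources remains open, as does the evaluation of Corollary~\ref{cor:cw} for Gaussian sources.

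\section*{Appendix A: Computability in Corollary~\ref{cor:cw}}

In the lossless case, conditioning on a value of $Q$ preserves the law $p$ of $\X$, so $Q$ can be dropped. A \emph{model} consists of independent $V_S$ and functions $g_j(V_{\partial j})$. Let $\hat p$ be the law of its output, and let $\Psi$ be the objective in \eqref{eq:weighted} evaluated with this output as $\X$. We approximate $\Psi^*=\min\{\Psi:\hat p=p\}$ from both sides.

\emph{From above.} Take an optimal model and a link $S$. Each value of $V_S$ makes the output a function of the other variables. These functions form a separable metric space under the probability of disagreement. So the range of $V_S$ splits into finitely many cells of diameter at most $\eta$ and one further cell of probability at most $\eta$.

In each cell, Carath\'eodory's theorem replaces the law of $V_S$ by a finitely supported law with the same mean output distribution. Couple the old and new variables within cells. The two outputs then differ with probability at most $2\eta$. By Fano's inequality, each $H(\X|V_\cA)$ changes by an amount that vanishes with $\eta$; when $S\in\cA$, condition on both versions of $V_S$.

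Repeating this for each link shows that finite models with $\hat p=p$ approach $\Psi^*$. For fixed alphabets and functions, these models form a semialgebraic set defined over $\mathbb Q$. Its algebraic points are dense and can be enumerated. This gives upper bounds converging to $\Psi^*$.

\emph{From below.} From an optimal model draw $m$ independent samples of each $V_S$. Form a new model in which each link carries a uniform index into its samples. Given the indices on $\cA$, each output probability is an unbiased estimate of the corresponding value of $P_{\X|V_\cA}$. Its variance is at most $|\cF|/m$, because two selections with no further index in common are conditionally independent. Entropy is uniformly continuous. So some realization has $\|\hat p-p\|_1\le\eta_m$ and $\Psi\le\Psi^*+\eta_m$, for a computable rational sequence $\eta_m\to0$.

Let $\psi_m$ be the least $\Psi$ among the finitely many models with all $V_S$ uniform on $[m]$ and $\|\hat p-p\|_1\le\eta_m$. Then $\psi_m-\eta_m\le\Psi^*$. Pass the output of a minimizer through a channel that produces $\X\sim p$ and alters it with probability at most $\eta_m$. The achievability part of Theorem~\ref{thm:wyner} then gives distortions at most $\eta_m$, with $R_t\le H(\hat p)$ and $R_r\le\psi_m$. Limit points of these tuples lie on the lossless Pangloss face, so $\liminf\psi_m\ge\Psi^*$. Hence the lower bounds $\psi_m-\eta_m$ converge to $\Psi^*$.

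\section*{Appendix B: Laminar Networks}

Here the argument of \cite{GW} applies. The links strictly containing $S$ form a chain, which we denote by $S^+$. The pair $(R,\D)$ is achievable if and only if, up to closure, there are $Q$ independent of $\X$ and variables $U_S$ with
\[
R_S\ge I(\X;U_S|Q,U_{S^+}),\qquad D_j\ge \mathbb E\,d_j\big(X_j,g_j(Q,U_{\partial j})\big).
\]
For achievability, use superposition codebooks and choose the codewords from the largest links downwards. For the converse, take $U_S=W_S$ and $Q=(i,\X^{i-1})$ for a uniformly random time $i$, and apply the chain rule to $I(\X^n;W_S|W_{S^+})$.

Give the rates weights $w_S$ and the distortions weights $w_j'$. Define functions of a source distribution $p$ recursively by
\[
\Phi_S=w_SH+\operatorname{conv}(\phi_S-w_SH),
\]
where $H=H(p)$ and $\operatorname{conv}$ is the lower convex envelope. For a private link, $\phi_{\{j\}}(p)=w_j'\min_{\hat x}\mathbb E_p\,d_j(X_j,\hat x)$. For any other link, $\phi_S$ is the sum of $\Phi_{S'}$ over the maximal links $S'\subsetneq S$. In the lossless case, start instead from $\Phi_{\{j\}}=w_{\{j\}}H(X_j)$.

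Choosing $U_S$ amounts to splitting the current posterior of $\X$ into a mixture, and the choices on disjoint links do not interact. So the weighted minimum is the sum of $\Phi_S(P_\X)$ over the maximal links. Taking a convex envelope does not increase uniform distance. Hence all these functions can be computed to any accuracy on a grid.

\section*{Appendix C: Proof of Lemma~\ref{lem:rigid}}

\begin{proof}
Let $\eta m$ bound all the error terms, where $0<\eta\to0$, and put $\tau=\eta^{1/3}$. A set $Z$ of coordinates lying on one side has $\rk(Z)\ge|Z|-\eta m$. Applying this to each side of $(E\cup E')^c$ in \eqref{eq:split} gives
\[
\rk(E\cup E')\le\min(|E|,|E'|)+2\eta m,\qquad\text{and hence}\qquad|E'|\ge|E|-3\eta m.
\]

Choose $E$ by including each left coordinate independently with probability $s$. Choose $F$ independently on the right with probability $t$. Let $\phi(s,t)=\mathbb E\rk(E\cup F)$. Since $\rk(E\cup F)\le\rk(E\cup E')+|F\setminus E'|$, we have
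\[
\phi(\tau,\tau)\le(2\tau-\tau^2+5\eta)m,\qquad\text{whereas}\qquad\phi(2\tau,0),\ \phi(0,2\tau)\ge(2\tau-\eta)m.
\]
By the mean value theorem, $\psi(\xi)=\phi(\tau+\xi,\tau-\xi)$ satisfies $\psi''(\xi)\ge(2-12\tau)m$ at some $|\xi|<\tau$. Fix $s=\tau+\xi$ and $t=\tau-\xi$.

Let $Z=E\cup F$, and let $V_Z$ be the subspace of vectors in $V$ that vanish on $Z$. Call two coordinates \emph{parallel} if they are nonzero and proportional as functionals on $V_Z$. For distinct $i,j\notin Z$, the quantity
\[
\rk(Z\cup\{i,j\})-\rk(Z\cup\{i\})-\rk(Z\cup\{j\})+\rk(Z)
\]
is $-1$ if $i$ and $j$ are parallel, and is $0$ otherwise. Put $w_i=1/(1-s)$ on the left and $w_i=-1/(1-t)$ on the right. The expected rank is multilinear in the inclusion probabilities, so differentiating twice gives
\[
\psi''(\xi)=\mathbb E\sum_{C}\Big[\sum_{i\in C}w_i^2-\Big(\sum_{i\in C}w_i\Big)^2\Big],
\]
where $C$ ranges over the parallel classes.

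The sum over $C$ never exceeds $2m+O(\tau m)$, and $\mathbb E|Z|=2\tau m$. So there is a set $Z$ of size $O(\tau m)$ for which the sum is $2m-O(\tau m)$. A class lying on one side contributes at most $0$. Hence the classes that meet both sides contain all but $O(\tau m)$ coordinates.

The left coordinates have rank at least $m-\eta m-|Z|$ on $V_Z$, and each class has rank one. So there are $m-O(\tau m)$ classes that meet both sides. Match one left and one right coordinate in each, extend this matching to a bijection $\sigma$, and take $V_0=V_Z$.
\end{proof}

\end{document}
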